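\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Nonvanishing of skein modules]{Polynomial representations and the nonvanishing of skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the empty link is nonzero in the Kauffman bracket skein module, over $\Q(q)$, of every oriented 3-manifold. For a closed manifold we show that the dimension is 1 only for connected sums of copies of $S^1\times S^2$, so the skein module recognizes $S^3$ among homology spheres. We also bound the dimension below by the degree of the trace field of the hyperbolic pieces.

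The proof cuts the manifold along tori and pairs polynomial representations of the $\mathfrak{sl}_2$ double affine Hecke algebra at $t=1$. A solid torus gives the sign representation, while the geometric pieces give the standard one.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The \emph{Kauffman bracket skein module} $K(M)$ of an oriented 3-manifold $M$ is the $\Q(q)$-vector space spanned by framed links in $M$, modulo the Kauffman bracket relations. Gunningham, Jordan and Safronov \cite{GJS23} proved that it is finite dimensional when $M$ is closed. In this paper we answer two basic questions in the opposite direction: whether $K(M)$ can be zero, and when it is as small as $K(S^3)$.

\subsection{Nonvanishing}
Detcherry, Kalfagianni and Sikora \cite{DKS25} showed that $K(M)\neq 0$ if $M$ is a rational homology sphere. Nonvanishing also follows from explicit computations for some families, such as products of a surface with a circle \cite{GM19, DW21} and torus bundles \cite{Kin23}. To our knowledge the general case has remained open. We prove the following (see Section \ref{sec_conclusion}).

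\begin{theorem}\label{thm_nonzero}
For every oriented 3-manifold $M$, the empty link is nonzero in $K(M)$.
\end{theorem}

Equivalently, the Kauffman bracket of links in a ball always extends to a $\Q(q)$-valued invariant of framed links in $M$ which satisfies the skein relations.

The proof gives a quantitative statement. For closed $M$, let $k_M$ be the number field generated by the traces of the holonomy groups of all hyperbolic pieces in the geometric decomposition of $M$. If there are no such pieces, then $k_M=\Q$.

\begin{theorem}\label{thm_degree}
If $M$ is closed, connected and oriented, then $\dim K(M)\geq [k_M:\Q]$.
\end{theorem}

\subsection{Manifolds with the smallest skein module}
It is shown in \cite{DKS25} that $\dim K(M)$ is at least the number of $\SL_2(\C)$ characters of $M$, provided that the skein module over $\Q[q^{\pm1}]$ is \emph{tame} (for example, finitely generated). Together with Zentner's theorem \cite{Zen18}, this shows that a tame integral homology sphere with $\dim K(M)=1$ is $S^3$. Tameness is hard to verify, and the next theorem needs no such hypothesis.

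\begin{theorem}\label{thm_one}
A closed, connected, oriented 3-manifold has $\dim K(M)=1$ if and only if it is a connected sum of $n\geq 0$ copies of $S^1\times S^2$. In particular, $S^3$ is the only rational homology sphere with $\dim K(M)=1$.
\end{theorem}

\begin{corollary}\label{cor_unknot}
If the skein module over $\Q(q)$ of the exterior of a knot in $S^3$ is isomorphic to that of the unknot, as a module over the skein algebra of the boundary torus, then the knot is trivial.
\end{corollary}

Our starting point is the dictionary used by Samuelson \cite{Sam19} to study iterated torus knots. In it the skein algebra of the torus is the spherical double affine Hecke algebra (DAHA) at $t=1$, and a solid torus is the \emph{sign} representation $P^-$. Gluing two solid tori is Cherednik's pairing, twisted by an element of $\SL_2(\Z)$. We apply such pairings along all the tori of a geometric decomposition at once.

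The main point is that the geometric pieces do not behave like solid tori. They behave like the \emph{standard} polynomial representation $P^+$ at $t=1$. For Seifert pieces this holds over $\Q(q)$ (Proposition \ref{prop_pants}). For hyperbolic pieces it holds at roots of unity, at the character of the complete structure (Proposition \ref{prop_sign}). Two transverse copies of $P^+$ always pair nontrivially, so the geometric structures on the pieces contribute to $K(M)$, although they do not glue to a representation of $\pi_1(M)$. To pass from roots of unity to generic $q$ we reduce modulo a prime (Lemma \ref{lemma_lift}), and this takes the place of tameness.

Several ingredients have precedents. The gluing formula of Section \ref{sec_gluing} is essentially due to Gunningham, Jordan and Vazirani \cite{GJV24}, and we include a short proof. Berest and Samuelson \cite{BS16} found the standard representation as a quotient of the skein module of the trefoil exterior. Our residue argument for Seifert pieces is modelled on the formulas of Lawrence and Rozansky \cite{LR99}. Lower bounds from roots of unity appear in \cite{GM19, DKS25}, and our use of congruences is in the spirit of \cite{Mur95, GSWZ24}. That an isolated character contributes to $K(M)$ is also what one expects from deformation quantization \cite{GS23}. Finally, quantum contributions which are excluded by the classical gluing also occur in the recent counterexamples to the AJ conjecture in \cite{LLS26}.

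The paper is organized as follows. Section \ref{sec_background} collects the facts we need about skein modules and geometric decompositions. In Section \ref{sec_gluing} we glue along tori and compute pairings. Sections \ref{sec_seifert} and \ref{sec_hyperbolic} treat the Seifert and hyperbolic pieces, and Section \ref{sec_proofs} assembles the proofs.

\section{Background}\label{sec_background}

\subsection{Kauffman bracket skein modules}\label{sec_kbsm}
Let $\Lambda=\Z[q^{\pm1}]$. For a commutative $\Lambda$-algebra $R$, we write $K_R(M)$ for the $R$-module spanned by isotopy classes of framed links in $M$, modulo
\[
L_+=qL_0+q^{-1}L_\infty,\qquad L\sqcup\bigcirc=-(q^2+q^{-2})L.
\]
Thus $K(M)=K_{\Q(q)}(M)$. The empty link is denoted $\varnothing$. We will use the following facts.
\begin{enumerate}
\item The quotient $C(M)=K_\Lambda(M)/(q+1)$ is a commutative ring under disjoint union. The ring $C(M)\otimes\C$ is the coordinate ring of the $\SL_2(\C)$ character scheme, and a knot $\gamma$ is the function $-\tr\gamma$ \cite{Bul97, PS00}.
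\item There is an isomorphism $K(M\#M')\cong K(M)\otimes K(M')$ sending $\varnothing$ to $\varnothing\otimes\varnothing$ \cite{Prz00}.
\item The spaces $K(S^3)$ and $K(S^1\times S^2)$ have dimension 1, and a lens space with fundamental group of order $n$ has dimension $\lfloor n/2\rfloor+1$. In each case $\varnothing\neq0$ \cite{HP93, HP95}.
\item Each $\chi\in H^1(M;\Z/2)$ gives an automorphism $L\mapsto(-1)^{\chi(L)}L$ of $K_R(M)$.
\end{enumerate}

\subsection{The torus and its polynomial representations}\label{sec_torus}
Let $T$ be an oriented torus and $H=H_1(T;\Z)$. The quantum torus $A$ has a basis $e_v$, $v\in H$, with
\[
e_ve_w=q^{v\cdot w}e_{v+w}.
\]
The group $\Z_2$ acts by $e_v\mapsto e_{-v}$. By the theorem of Frohman and Gelca \cite{FG00}, the skein algebra $K_R(T)$ of $T\times[0,1]$ is $A^{\Z_2}$, and a simple closed curve $u$ corresponds to $e_u+e_{-u}$. Reversing the orientation of $T$ gives the opposite algebra.

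For primitive $u\in H$ and $\varepsilon=\pm1$, define
\[
V(u,\varepsilon)=A/A(e_u-\varepsilon).
\]
If $u\cdot w=1$, the elements $Y^j=e_{jw}\cdot 1$, $j\in\Z$, form a basis, and $e_uY^j=\varepsilon q^{2j}Y^j$. Over $\Q(q)$ these eigenvalues are distinct, so $V(u,\varepsilon)$ is simple. The same holds for outer tensor products of such modules.

\begin{definition}
The \emph{standard representation} $P^+(u,\varepsilon)$ and the \emph{sign representation} $P^-(u,\varepsilon)$ are the $A^{\Z_2}$-submodules of $V(u,\varepsilon)$ consisting of the elements which are, respectively, even and odd under $Y\mapsto Y^{-1}$.
\end{definition}

The module $P^+(u,\varepsilon)$ is generated by $1$. The skein module of a solid torus with meridian $u$ is $P^-(u,-1)$. The core colored by the Chebyshev polynomial $S_{j-1}$ corresponds to $Y^j-Y^{-j}$, so $\varnothing=Y-Y^{-1}$ (see \cite{BS16, Sam19}).

At $q=-1$ the algebra $A$ is commutative. A \emph{central character} of $T$ is one of the four ring homomorphisms $e_v\mapsto\theta(v)\in\{\pm1\}$ of this algebra. It restricts to the point of $C(T)$ at which $\tr u=-2\theta(u)$ for all primitive $u$. The value $\theta(v)$ depends only on $v$ modulo 2. Since $\theta(u)\theta(w)\theta(u+w)=-1$ when $u\cdot w=1$, some primitive class has $\theta=-1$.

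\subsection{Roots of unity}\label{sec_roots}
Let $p$ be an odd prime and $\zeta=e^{2\pi i/p}$. In this subsection $R\subset\C$ is a subring containing $\zeta$, and $q=-\zeta$. The Chebyshev polynomial $T_p$, defined by $T_p(z+z^{-1})=z^p+z^{-p}$, is monic and odd, and $T_p(z)\equiv z^p$ modulo $p$.

\begin{theorem}[\cite{BW16, Le15}]
Replacing every component $\gamma$ of a link by $T_p(\gamma)$, and then taking disjoint union, defines an action $\Fr$ of the ring $C(M)$ on $K_R(M)$.
\end{theorem}

These references work over $\C$. However, each of the required identities takes place in a handlebody in $M$, and the skein module of a handlebody is free. The identities therefore hold over $R$.

\begin{lemma}\label{lemma_fg}
If $M$ is compact and connected, then $C(M)$ is a finitely generated ring, and $K_R(M)$ is a finitely generated module over $C(M)\otimes R$.
\end{lemma}
\begin{proof}
It suffices to treat a handlebody $F\times[0,1]$, with $F$ a punctured disc, since the skein module of $M$ is a quotient of such a skein module. Multicurves on $F$ form a basis, and their normal coordinates form a finitely generated monoid. The product of two multicurves is a power of $q$ times their sum in this monoid, plus lower terms \cite{AF17, FKL19}. Hence there are simple closed curves $\alpha_1,\ldots,\alpha_m$ whose ordered monomials $\alpha_1^{j_1}\cdots\alpha_m^{j_m}$ span over $\Lambda$. Since $T_p$ is monic, the monomials with all $j_i<p$ generate under $\Fr$.
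\end{proof}

For a character $\xi:C(M)\to\C$, let $K_M[p,\xi]$ be the largest quotient of $K_\C(M)$ on which $\Fr(c)$ acts by $\xi(c)$ for all $c$. It is finite dimensional.

\begin{theorem}[\cite{FKL25}]\label{thm_fkl}
If $M$ is closed and connected and $\xi$ is the character of an irreducible representation, then $K_M[p,\xi]$ has dimension 1.
\end{theorem}

On the torus, $\Fr$ is given by the homomorphism $e_v\mapsto e_{pv}$, whose image is central in $A$.

\begin{lemma}\label{lemma_simple}
Let $\theta$ be a central character of $T$. There are exactly two simple $K_\C(T)$-modules on which $\Fr$ acts through $\theta$. They are $W^+$ and $W^-$, of dimensions $(p+1)/2$ and $(p-1)/2$. For every primitive $u$, the module $W^\pm$ is a quotient of $P^\pm(u,\theta(u))$.
\end{lemma}
\begin{proof}
Every simple $A^{\Z_2}$-module is the space of invariants in a simple $A\rtimes\Z_2$-module $U$. Suppose $\Fr$ acts through $\theta$. The central elements $e_{pv}-\theta(v)$ of $A$ then act nilpotently on $U$, because
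\[
(e_{pv}-\theta(v))^2=e_{pv}\bigl(e_{pv}+e_{-pv}-2\theta(v)\bigr).
\]
They generate a $\Z_2$-stable ideal, so they act by zero. The quotient of $A$ by this ideal is a $p\times p$ matrix algebra, with simple module
\[
V(u,\theta(u))/(Y^p-\theta(w)),\qquad u\cdot w=1.
\]
Thus $U$ is this module, with $\Z_2$ acting by plus or minus the involution $Y\mapsto Y^{-1}$. The even and odd parts have the stated dimensions.
\end{proof}

The lemma applies equally to right modules. Comparing dimensions, the right module $W^\pm$ is dual to the left module $W^\pm$. Hence
\begin{equation}\label{eq_Wpair}
W^+\otimes_{K_\C(T)}W^+\neq0,\qquad W^-\otimes_{K_\C(T)}W^-\neq0.
\end{equation}

\subsection{Geometric decompositions}
Let $\Pi$ be the product of a pair of pants with a circle. We call a compact connected 3-manifold \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume. For two slopes on a torus we write $\Delta$ for their intersection number.

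\begin{lemma}\label{lemma_decomp}
Let $M$ be closed, oriented and prime. Suppose it is not $S^3$, $S^1\times S^2$, a lens space or a torus bundle. Then $M$ can be cut along disjoint tori into hyperbolic pieces, copies of $\Pi$, and solid tori, in such a way that each solid torus is glued to a copy of $\Pi$ with $\Delta(\text{meridian},\text{fiber})\geq2$. The hyperbolic pieces are those of the geometric decomposition.
\end{lemma}
\begin{proof}
By geometrization, the JSJ tori cut $M$ into hyperbolic and Seifert pieces. Let $S$ be a Seifert piece. From its base remove a disc around each cone point, and enough M\"obius bands to leave an orientable surface $F$. Over each M\"obius band lies the twisted $I$-bundle $Q$ over the Klein bottle. This also fibers over a disc with two cone points of order 2, so it is a copy of $\Pi$ with two solid tori attached with $\Delta=2$.

If $F$ has negative Euler characteristic, we cut it into pairs of pants. Otherwise $F$ is a sphere, disc, annulus or torus. Our hypotheses then leave three possibilities: $S$ is $Q$, a union of two copies of $Q$, or a union of $Q$ with a solid torus. In the last case, compare the meridian with the fiber of the second fibration of $Q$. The value $\Delta=0$ gives $\mathbb{RP}^3\#\mathbb{RP}^3$, and $\Delta=1$ gives a lens space or $S^1\times S^2$. So $\Delta\geq2$.
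\end{proof}

Let $N$ be an oriented hyperbolic manifold with boundary tori $T_1,\ldots,T_k$, where $k\geq0$. Let $\rho$ be a lift to $\SL_2(\C)$ of the holonomy of an orientation-preserving developing map. The restriction of $\rho$ to each $T_i$ gives a central character. Let $\tau_i:H_1(T_i;\Z)\to\C$ record the translations by which $\pi_1(T_i)$ acts on a horosphere. It extends to a real linear isomorphism, whose orientation type with respect to the boundary orientation is the same for all $N$ and $i$. The following facts are due to Weil, Thurston, and Neumann and Zagier; see \cite{NZ85}, \cite[Appendix B]{BP01} and \cite[Chapter 8]{Kap01}.

\begin{theorem}\label{thm_hyp}
With this notation, the following hold.
\begin{enumerate}
\item The Zariski tangent space of the character scheme at $\rho$ has linear coordinates $c_1,\ldots,c_k$ such that $d(\tr w)=c_i\,\tau_i(w)^2\tr w$ for all $w\in H_1(T_i;\Z)$.
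\item The holonomy of $N$ is a limit of holonomies of closed hyperbolic Dehn fillings of $N$.
\item The traces of $\rho$ generate a number field which is not real.
\end{enumerate}
\end{theorem}

To make the lifts on adjacent pieces compatible we use a spin structure (compare \cite{Cal06}).

\begin{lemma}\label{lemma_spin}
Given a decomposition as in Lemma \ref{lemma_decomp}, one can choose a central character $\theta$ on each cutting torus so that:
\begin{enumerate}
\item $\theta(u)=1$ if $u$ is the meridian of a solid torus piece;
\item $\theta$ takes the same value on the three boundary fibers of each copy of $\Pi$;
\item each hyperbolic piece has a lift $\rho$ which restricts to $\theta$ on all its boundary tori.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a spin structure on $M$. A translation-invariant frame on a torus $T$, together with the normal vector, is a section of the frame bundle over $T$. Let $\delta(v)\in\Z/2$ be zero exactly when this section lifts to a closed loop in the spin bundle along $v$. Then $\delta$ is a homomorphism, and $\theta(u)=-(-1)^{\delta(u)}$, for primitive $u$, defines a central character.

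Along a meridian, the section makes one full turn relative to a frame on the meridian disc, which gives (1). The three fibers of $\Pi$ are isotopic as framed knots, which gives (2). For (3), the frame bundle of a hyperbolic piece is $\Gamma\backslash\mathrm{PSL}_2(\C)$, and the spin structure determines a lift $\rho$ of $\Gamma$. Along a peripheral curve $u$ the section is a path of unipotent matrices. So $\delta(u)=0$ exactly when $\tr\rho(u)=2$.
\end{proof}

\section{Gluing along tori}\label{sec_gluing}
In this section the ground field is $\Q(q)$.

\subsection{The gluing formula}
The \emph{skein category} of a surface $\Sigma$ has finite sets of framed points as objects. Its morphisms are linear combinations of framed tangles in $\Sigma\times[0,1]$, modulo the skein relations. The next lemma comes from the braid relations underlying the DAHA; compare \cite{GJV24}.

\begin{lemma}\label{lemma_factor}
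In the skein category of a torus, the identity of an object with $n\geq2$ points is a linear combination of morphisms which factor through $n-2$ points.
\end{lemma}
\begin{proof}
Let $I$ be the two-sided ideal spanned by such morphisms in the endomorphism algebra. Framing all braids by a constant vector field gives a homomorphism from the braid group of the torus to the units of this algebra. Modulo $I$, each standard half twist $\sigma_j$ is the scalar $q$.

Place the points along the diagonal of a square torus. Let $a$ move the first point once around horizontally, and let $b_j$ move the $j$th point once around vertically. In the braid group:
\begin{itemize}
\item $b_{j+1}$ is obtained from $b_j$ by multiplying on both sides by $\sigma_j^{\pm1}$;
\item the commutator of $a$ and $b_2$ is conjugate to $\sigma_1^{\pm2}$;
\item $b_1\cdots b_n$ is central, since it translates all the points at once.
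\end{itemize}
Modulo $I$, the first relation makes every $b_j$ a scalar multiple of $b_1$. The second then gives $ab_1=q^{\pm2}b_1a$, and the third shows that $b_1^n$ commutes with $a$. Therefore $q^{2n}-1\in I$, and so $1\in I$.
\end{proof}

Let $\Sigma$ be a union of disjoint tori in the interior of $M$, and let $M'$ be $M$ cut along $\Sigma$. The two copies of $\Sigma$ make $K(M')$ a bimodule over $K(\Sigma)$.

\begin{proposition}\label{prop_glue}
The natural map
\[
K(M')\big/\operatorname{span}\{am-ma: a\in K(\Sigma),\ m\in K(M')\}\longrightarrow K(M)
\]
is injective. Its image is spanned by the links which meet each component of $\Sigma$ an even number of times.
\end{proposition}
\begin{proof}
By the gluing theorem for skein modules \cite{Wal06} (see also \cite{GJS23}), $K(M)$ is the direct sum of the relative skein modules $K(M';X,X)$ over the objects $X$ of the skein category of $\Sigma$, modulo moving morphisms from one side of $\Sigma$ to the other. Morphisms preserve the parity of the number of points on each torus, so $K(M)$ splits according to these parities.

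If $X$ is even on each torus, Lemma \ref{lemma_factor} and induction give $\mathrm{id}_X=\sum_i g_if_i$, with $f_i:X\to\varnothing$ and $g_i:\varnothing\to X$. Then $m\mapsto\sum_if_img_i$ respects the gluing relations, and it is an inverse to the natural map on the even summand.
\end{proof}

\subsection{Pairings of polynomial representations}
In the next lemma the first factor is a module for the oppositely oriented torus, so it is a right module.

\begin{lemma}\label{lemma_pair}
Let $u,u'$ be primitive, and let $\Delta=|u\cdot u'|$.
\begin{enumerate}
\item If $\Delta\geq1$, or if $\Delta=0$ and $\varepsilon=\varepsilon'$, then $1\otimes1$ is nonzero in $P^+(u',\varepsilon')\otimes_{K(T)}P^+(u,\varepsilon)$.
\item If $\Delta\geq3$, or if $\Delta=2$ and $\varepsilon'=1$, then $1\otimes\varnothing$ is nonzero in $P^+(u',\varepsilon')\otimes_{K(T)}P^-(u,-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
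Both tensor products map to
\[
A\big/\bigl((e_{u'}-\varepsilon')A+A(e_u-\varepsilon)\bigr)=V(u,\varepsilon)/(e_{u'}-\varepsilon')V(u,\varepsilon),
\]
where $\varepsilon=-1$ in (2). If $\Delta=0$, then $e_{u'}$ is diagonal in the basis $Y^j$ and has eigenvalue $\varepsilon$ on $1$. If $\Delta\geq1$, it sends $Y^j$ to a nonzero multiple of $Y^{j\pm\Delta}$, so any $\Delta$ consecutive powers of $Y$ form a basis of the quotient. This proves (1), and also (2) for $\Delta\geq3$.

For $\Delta=2$, let $w=(u+u')/2$, which is integral and satisfies $u\cdot w=\pm1$. Then $\varnothing$ is a nonzero multiple of $(e_w-e_{-w})\cdot1$. We have $e_{u'}e_{-w}e_u=e_w$, so $e_w=\varepsilon\varepsilon'e_{-w}=-e_{-w}$ in the quotient. Hence $e_w-e_{-w}=2e_w\neq0$.
\end{proof}

\subsection{Torus bundles}
The following is contained in Kinnear's computation \cite{Kin23}. We give the short argument for the part we need.

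\begin{lemma}\label{lemma_bundle}
If $M$ is a torus bundle, then $\varnothing\neq0$ and $\dim K(M)\geq2$.
\end{lemma}
\begin{proof}
For $g\in\SL(H)$, define a functional $t_g$ on $A$ by $t_g(e_{y-gy})=q^{gy\cdot y}$, and $t_g(e_v)=0$ for $v\notin(1-g)H$. A direct check shows that $t_g$ is well defined and that $t_g(ab)=t_g(g(b)a)$. If $g$ is the monodromy, it follows that both $t_g$ and $t_{-g}$ restrict to functionals on the quotient in Proposition \ref{prop_glue}.

Both functionals are $\Z_2$-invariant and take the value 1 on $\varnothing$, so it remains to show that they differ. Their supports have indices $|2-\tr g|$ and $|2+\tr g|$, where $0$ means infinite index. So we may assume $\tr g=0$ and $g^2=-1$. For $y\neq0$ we then have $gy\cdot y\neq0$ and $y-gy=(1+g)(-gy)$. The values of the two functionals on $e_{y-gy}$ are $q^{gy\cdot y}$ and $q^{-gy\cdot y}$.
\end{proof}

\section{Seifert pieces}\label{sec_seifert}
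We continue to work over $\Q(q)$. Let $T_1,T_2,T_3$ be the boundary tori of $\Pi$, let $f_i$ be the fiber on $T_i$, and let $B=K(T_1)\otimes K(T_2)\otimes K(T_3)$.

\begin{proposition}\label{prop_pants}
For each $\varepsilon=\pm1$ there is a surjection of $B$-modules
\[
K(\Pi)\longrightarrow P^+(f_1,\varepsilon)\otimes P^+(f_2,\varepsilon)\otimes P^+(f_3,\varepsilon),\qquad\varnothing\mapsto1\otimes1\otimes1.
\]
\end{proposition}
\begin{proof}
We first note that $K(\Pi)=B\cdot\varnothing$, as in \cite{DM09}. Project a link generically to the pair of pants and resolve all crossings. The projection of each resulting link is a union of disjoint trivial or boundary parallel circles, so the link can be isotoped into a collar of $\partial\Pi$.

It therefore suffices to show that if $b\in B$ kills $\varnothing$, then it kills $1\otimes1\otimes1$. Twisting by a class $\chi\in H^1(\Pi;\Z/2)$ which is nonzero on the fiber exchanges the two values of $\varepsilon$, so we may take $\varepsilon=-1$.

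Identify $\Pi$ with the exterior in $S^3$ of an unknot $C_1$ together with two of its meridians $C_2,C_3$. In terms of the meridians $m_i$ and longitudes $l_i$ of this link, the fibers are $m_1,l_2,l_3$. Given a skein in $\Pi$, color each $C_i$ by $S_{n_i-1}$ and take the Kauffman bracket in $S^3$. This defines a $B$-linear map from $K(\Pi)$ to functions of $(n_1,n_2,n_3)\in\Z^3$ which are odd in each variable. With suitable orientations, $e_{m_i}$ acts as multiplication by $-x_i$, where $x_i=q^{2n_i}$, and $e_{l_i}$ acts as the shift $n_i\mapsto n_i+1$.

By the formula for the colored Hopf link, for $n_1\neq0$ the image of $\varnothing$ is a nonzero constant times
\begin{equation}\label{eq_keychain}
\frac{1}{x_1-x_1^{-1}}\sum_{\sigma,\tau=\pm1}\sigma\tau\,G_{\sigma\tau},\qquad G_{\sigma\tau}=(-1)^{n_1+n_2+n_3}q^{2n_1(\sigma n_2+\tau n_3)}.
\end{equation}
Consider the spaces $\Q(q)(x_1)[x_2^{\pm1},x_3^{\pm1}]\,G_{\sigma\tau}$ of functions defined for $n_1\gg0$. Each is stable under $A^{\otimes3}$. They are free over the indicated rings and their sum is direct, because for fixed large $n_1$ the terms of a given element are distinct exponentials in $(n_2,n_3)$. Write $G=G_{++}$, and let $\cM$ be the corresponding summand. If $b\cdot\varnothing=0$, then $b$ kills \eqref{eq_keychain}, so it kills $G/(x_1-x_1^{-1})\in\cM$.

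Let $\cM_0=\Q(q)[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]\,G$, which is a submodule of $\cM$. By partial fractions, the module $\cM/\cM_0$ is a direct sum indexed by the $q^{2\Z}$-orbits of poles in $x_1$. Since
\[
\frac{2}{x_1-x_1^{-1}}=\frac1{x_1-1}+\frac1{x_1+1},
\]
the element $b$ kills the class $\omega\neq0$ of $G/(x_1-1)$ in $\cM/\cM_0$.

Each of $e_{m_1},e_{l_2},e_{l_3}$ multiplies $G/(x_1-1)$ by $-x_1$, so it multiplies $\omega$ by $-1$. Hence there is a nonzero map of $A^{\otimes 3}$-modules
\[
V(f_1,-1)\otimes V(f_2,-1)\otimes V(f_3,-1)\longrightarrow\cM/\cM_0,\qquad1\otimes1\otimes1\mapsto\omega.
\]
Its source is simple, so it is injective. Thus $b$ kills $1\otimes1\otimes1$.
\end{proof}

\section{Hyperbolic pieces}\label{sec_hyperbolic}

\subsection{Networks}
Proposition \ref{prop_pants} lets us replace each copy of $\Pi$ by three separate copies of $P^+$. We need a name for the resulting objects.

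\begin{definition}
A \emph{node} is one of the following:
\begin{enumerate}
\item a compact, connected, oriented 3-manifold $N$ whose boundary is a union of tori, with the module $K_\Lambda(N)$;
\item a \emph{cap}, which is an oriented torus with a module $P^+(u,\varepsilon)$ over $\Lambda$.
\end{enumerate}
A \emph{network} is a finite set of nodes whose tori are all glued in pairs, reversing orientation. Its module $\cN$ is the tensor product over $\Lambda$ of the modules of the nodes, modulo the relations $am=ma$ for $a$ in the skein algebra of each glued torus.
\end{definition}

We write $\varnothing\in\cN$ for the tensor product of the empty links and the generators $1$ of the caps.

At $q=-1$ the module of a cap is the quotient ring $\Z[Y+Y^{-1}]$ of $C(T)$. Therefore $\cC=\cN/(q+1)$ is a finitely generated commutative ring. A \emph{point} $\xi:\cC\to\C$ is a choice of a point for each node, such that the two restrictions to each torus agree. For $s\in\cN$ we write $\xi(s)$ for the value of $\xi$ on the class of $s$.

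Now let $q=-\zeta\in R$, as in Section \ref{sec_roots}. On $V(u,\varepsilon)$ the central element $e_{pu}$ acts by $\varepsilon$. So $\Fr$ makes the module of a cap a finitely generated module over $\Z[Y+Y^{-1}]\otimes R$. The actions $\Fr$ on the nodes commute with the actions of the boundary tori. Moreover, for a curve $\gamma$ on a glued torus, $\Fr(\gamma)$ acts from either side as the element $T_p(\gamma)$ of its skein algebra. Hence $\Fr$ descends to an action of $\cC$ on $\cN\otimes_\Lambda R$, which is finitely generated over $\cC\otimes R$ by Lemma \ref{lemma_fg}. We define $\cN[p,\xi]$ to be the largest quotient of $\cN\otimes_\Lambda\C$ on which $\Fr$ acts through $\xi$.

\begin{definition}
A point $\xi$ of a network is \emph{geometric} if the following hold. Every node is hyperbolic, a solid torus, or a cap. Every torus has a hyperbolic node on at least one side. On each hyperbolic node $\xi$ is the character of a lift $\rho$ as in Theorem \ref{thm_hyp}.
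\end{definition}

\begin{lemma}\label{lemma_rigid}
The Zariski tangent space of $\cC\otimes\C$ at a geometric point is zero.
\end{lemma}
\begin{proof}
On each side of a torus $T$, a tangent vector gives the first order variation
\[
d(\tr w)=c\,\tau(w)^2\tr w,\qquad w\in H_1(T;\Z),
\]
for a scalar $c$. On a hyperbolic side this is Theorem \ref{thm_hyp}(1). On a cap or solid torus with slope $u$, the eigenvalue of $w$ is $\pm e^{z(u\cdot w)}$ and $z^2$ is a local coordinate. So the formula holds with $\tau(w)=u\cdot w$. In all cases the tangent vector is determined by these scalars.

The two sides of $T$ give $c\tau^2=c'\tau'^2$. If one side is a cap or solid torus, then one of $\tau,\tau'$ has real rank 1 and the other has real rank 2. If both sides are hyperbolic, then $\tau$ and $\tau'$ induce opposite orientations on $T$. In neither case are they proportional over $\C$, so $c=c'=0$.
\end{proof}

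\subsection{From roots of unity to generic $q$}
We call $s\in\cN$ \emph{torsion} if it vanishes in $\cN\otimes_\Lambda\Q(q)$.

\begin{lemma}\label{lemma_lift}
Let $\xi$ be a point of a network at which the Zariski tangent space is zero. If $\cN[p,\xi]\neq0$ for infinitely many primes $p$, then $\xi(s)=0$ for every torsion element $s\in\cN$.
\end{lemma}
\begin{proof}
The point $\xi$ is isolated, so it takes values in $O_F[1/m]$ for some number field $F\subset \C$ and some integer $m$. The module $\Omega_{\cC/\Z}\otimes_{\cC,\xi}O_F[1/m]$ is finitely generated and torsion, so after enlarging $m$ it is zero.

Suppose that $g(q)s=0$ with $0\neq g\in\Lambda$, and that $\xi(s)\neq0$. Enlarge $m$ so that $\xi(s)$ is a unit. Choose an odd prime $p\nmid m$ with $g(-\zeta)\neq0$ and $\cN[p,\xi]\neq0$. Let $R$ be the localization of the ring of integers of $F(\zeta)$ at a prime above $p$, and let $k$ be its residue field. Put
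\[
L=(\cN\otimes_\Lambda R)\big/\bigl(\Fr(c)-\xi(c):c\in\cC\bigr).
\]
This is a finitely generated $R$-module with $L\otimes_R\C=\cN[p,\xi]$.

In $k$ we have $\zeta=1$ and $T_p(z)=z^p$. Thus $\cN\otimes_\Lambda k=\cC\otimes k$, and $\Fr(c)$ acts on it as multiplication by $c^p$. Let $\bar\xi:\cC\to k$ be the reduction of $\xi$, and let $\xi'$ be its composition with the inverse of the Frobenius automorphism of $k$. Then
\[
L\otimes_Rk=(\cC\otimes k)\big/\bigl((c-\xi'(c))^p:c\in\cC\bigr).
\]
This is a local ring with residue field $k$ and nilpotent maximal ideal $\mathfrak m$. The module $\Omega_{\cC/\Z}$ vanishes at $\bar\xi$, and hence at $\xi'$. So $\mathfrak m=\mathfrak m^2$, and $L\otimes_Rk=k$.

The image of $s$ in $L\otimes_Rk$ is $\xi'(s)\neq0$. By Nakayama's lemma, $s$ generates $L$. But $s$ is killed by $g(-\zeta)\neq0$, so $L\otimes_R\C=0$. This is a contradiction.
\end{proof}

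\subsection{The sign at a cusp}
We now prove the analogue of Proposition \ref{prop_pants} for hyperbolic pieces. The idea is that a quotient $W^-$ at a cusp would pair with a solid torus, and the complete structure would then survive a Dehn filling.

\begin{proposition}\label{prop_sign}
Let $N$ be hyperbolic with $k\geq0$ boundary tori, and let $\rho$ be a lift of its holonomy. For all sufficiently large $p$, the module $K_N[p,\rho]$ has $W^+\otimes\cdots\otimes W^+$ as a quotient, with one factor for each boundary torus.
\end{proposition}
\begin{proof}
We first show that $K_N[p,\rho]\neq0$. By Lemma \ref{lemma_fg}, the set $Z$ of characters $\xi$ with $K_N[p,\xi]\neq0$ is closed. The skein module of $N$ surjects onto that of any Dehn filling. So by Theorem \ref{thm_fkl}, $Z$ contains the lifts of the holonomies of all closed hyperbolic fillings. By Theorem \ref{thm_hyp}(2), it contains some lift of the holonomy of $N$. Since $T_p$ is odd, $Z$ is stable under $H^1(N;\Z/2)$, which acts transitively on the lifts. Hence $\rho\in Z$.

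Let $\theta_i$ be the central character of $\rho$ on $T_i$. By Lemma \ref{lemma_simple}, a simple quotient of $K_N[p,\rho]$ has the form $W^{\eta_1}\otimes\cdots\otimes W^{\eta_k}$ for some signs $\eta_i$. Suppose that one sequence $\eta$ containing a minus sign, say $\eta_1=-$, occurs for infinitely many $p$.

Choose primitive classes $u_i$ on $T_i$ with $\theta_i(u_i)=-1$. Form a network from $N$ by attaching a solid torus with meridian $u_i$ if $\eta_i=-$, and the cap $P^+(u_i,-1)$ if $\eta_i=+$. The character of $\rho$ extends to a geometric point $\xi$ of this network. By Lemma \ref{lemma_simple} and \eqref{eq_Wpair}, we have $\cN[p,\xi]\neq0$ for infinitely many $p$. By Lemmas \ref{lemma_rigid} and \ref{lemma_lift}, every torsion element of $\cN$ vanishes at $\xi$.

On the other hand, $\rho(u_1)$ is a nontrivial unipotent matrix, and the image of $\rho$ spans all $2\times2$ matrices. So there is $\gamma\in\pi_1(N)$ with $\tr\rho(\gamma u_1)\neq\tr\rho(\gamma)$. Let $L$ be a framed knot representing $\gamma$. Let $L'$ represent $\gamma u_1$ and be obtained by sliding $L$ over the meridian disc of the first solid torus. These framed knots are isotopic in the union of $N$ with that solid torus. By the injectivity in Proposition \ref{prop_glue}, the element $s=L'-L$ is torsion in $\cN$. But $\xi(s)\neq0$, which is a contradiction.
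\end{proof}

\begin{corollary}\label{cor_network}
Suppose a network consists of hyperbolic nodes and caps, and has a geometric point $\xi$. Then $\varnothing$ is nonzero in $\cN\otimes_\Lambda\Q(q)$. The dimension of this space is at least the degree $d$ of the field generated by the values of $\xi$.
\end{corollary}
\begin{proof}
By Proposition \ref{prop_sign}, Lemma \ref{lemma_simple} and \eqref{eq_Wpair}, we have $\cN[p,\xi]\neq0$ for all large $p$. So torsion elements vanish at $\xi$, by Lemmas \ref{lemma_rigid} and \ref{lemma_lift}. In particular $\varnothing$ is not torsion.

Choose $s_1,\ldots,s_d\in\cN$ whose values $\xi(s_i)$ are linearly independent over $\Q$. Suppose that $\sum g_is_i$ is torsion, with $g_i\in\Lambda$ not all zero. After dividing by a power of $q+1$, the integers $g_i(-1)$ are not all zero. Then $\sum g_i(-1)\xi(s_i)=0$, which is impossible.
\end{proof}

\section{Proofs of the main theorems}\label{sec_proofs}

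\subsection{The geometric contribution}
\begin{proposition}\label{prop_geometric}
Let $M$ be as in Lemma \ref{lemma_decomp}. Then $\varnothing\neq0$ in $K(M)$, and $\dim K(M)\geq[k_M:\Q]$.
\end{proposition}
\begin{proof}
Cut $M$ as in Lemma \ref{lemma_decomp}, and choose $\theta$ as in Lemma \ref{lemma_spin}. By Proposition \ref{prop_glue}, $K(M)$ contains the tensor product $K^{\mathrm{ev}}$ of the skein modules of the pieces, modulo the gluing relations. To each copy of $\Pi$, with fiber $f$, apply Proposition \ref{prop_pants} with $\varepsilon=\theta(f)$. We obtain a surjection
\begin{equation}\label{eq_quotient}
K^{\mathrm{ev}}\longrightarrow\bigl(\cN\otimes_\Lambda\Q(q)\bigr)\otimes\bigotimes_T\bigl(P^+\otimes_{K(T)}P^\pm\bigr).
\end{equation}
Here $\cN$ is the module of the network formed by the hyperbolic pieces and the caps adjacent to them, and $\cN=\Lambda$ if there are no hyperbolic pieces. The last product runs over the tori which are not adjacent to a hyperbolic piece. Its factor has $P^+$ if $T$ joins two boundary components of copies of $\Pi$, and $P^-$ if $T$ bounds a solid torus piece.

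By Lemma \ref{lemma_pair}, the image of $\varnothing$ is nonzero in each of these factors. Indeed, parallel fibers on $T$ have the same value of $\theta$. If a fiber $f$ meets a meridian $u$ twice, then $f\equiv u$ modulo 2, so $\theta(f)=\theta(u)=1$.

By Lemma \ref{lemma_spin}(3), the lifted holonomies and the characters $\theta$ on the caps form a geometric point of the network. Its values generate $k_M$. The claim now follows from Corollary \ref{cor_network}.
\end{proof}

\subsection{Graph manifolds}
If there are no hyperbolic pieces, Theorem \ref{thm_one} requires a second contribution. We find it in the kernel of \eqref{eq_quotient}, by evaluating at roots of unity as in \cite{GM19}.

\begin{proposition}\label{prop_graph}
Let $M$ be as in Lemma \ref{lemma_decomp}, with no hyperbolic pieces. Then the map \eqref{eq_quotient} has nonzero kernel, and so $\dim K(M)\geq2$.
\end{proposition}
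\begin{proof}
Write each solid torus as a disc times a circle, so that every piece has a fiber. On each cutting torus, join the two fibers by a sequence of slopes in which consecutive slopes meet once. Use at least two intermediate slopes, and insert an annulus times a circle with each of them as its fiber. This presents $M$ as a plumbing of circle bundles over spheres. The plumbing graph has no loops or multiple edges. Let $\mathcal V$ be its set of vertices. Each $v\in\mathcal V$ has a valence $d_v\leq3$, an Euler number $e_v$, and a fiber $f_v$, which we frame by a vertical annulus.

For $\kappa\in\Z^{\mathcal V}$, let $s_\kappa\in K^{\mathrm{ev}}$ be the union over $v$ of the skeins
\[
(f_v^2-4)\,T_{|\kappa_v|}(-f_v),
\]
where $T_j(z+z^{-1})=z^j+z^{-j}$. At least one piece is a copy of $\Pi$. There $f_v$ acts on $1\otimes1\otimes1$ by $\pm2$, and the other fibers lie in a collar of the boundary. So $s_\kappa$ is in the kernel of \eqref{eq_quotient}. We must show that $s_\kappa\neq0$ for some $\kappa$.

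We use the $SO(3)$ Witten--Reshetikhin--Turaev invariant $Z_p$ at $q=-\zeta$, which is a linear functional on $K_\C(M)$ \cite{BHMV95}. If $s_\kappa=0$ in $K(M)$, then $Z_p(s_\kappa)=0$ for all large $p$.

The state space of a torus has a basis indexed by $n\in(\Z/p\smallsetminus0)/\pm1$, on which the fiber acts by $-(\zeta^{2n}+\zeta^{-2n})$. Up to nonzero constants:
\begin{itemize}
\item a sphere with $d$ holes times a circle gives the diagonal tensor with entries $(\zeta^{2n}-\zeta^{-2n})^{2-d}$;
\item a Dehn twist along the fiber acts by $\zeta^{n^2}$;
\item exchanging fiber and section acts by the matrix $\zeta^{2nn'}-\zeta^{-2nn'}$.
\end{itemize}
(See \cite{BHMV95} and \cite[Chapter X]{Tur94}.) Put $x_v=\zeta^{2n_v}$. With a suitable sign convention for the $e_v$, it follows that $Z_p(s_\kappa)$ is a nonzero constant times
\begin{equation}\label{eq_gauss}
\sum_{n\in(\Z/p)^{\mathcal V}}x^\kappa\,U(n),\qquad U=\prod_v(x_v-x_v^{-1})^{4-d_v}\sum_\sigma\Bigl(\prod_{vw}\sigma_{vw}\Bigr)G_\sigma.
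\end{equation}
Here $\sigma$ runs over the assignments of signs to the edges $vw$, and
\[
G_\sigma(n)=\zeta^{\sum_ve_vn_v^2+2\sum_{vw}\sigma_{vw}n_vn_w}.
\]
We have used that $U$ is even in each $n_v$ and vanishes when $n_v=0$.

Now treat $\zeta$ as an indeterminate, and let $\cG=\bigoplus_\sigma\Q(\zeta)[x_v^{\pm1}]\,G_\sigma$. This is a module over the quantum torus generated by the $x_v$ and the shifts $D_v:n_v\mapsto n_v+1$. For fixed $\sigma$, consider the commuting operators
\[
x_v^{-e_v}\prod_{w\sim v}x_w^{-\sigma_{vw}}\,D_v,\qquad v\in\mathcal V.
\]
They act diagonally on the monomial basis of the $\sigma$-summand, with distinct joint eigenvalues. On any other summand one of them has no eigenvector. So the summands are simple and pairwise nonisomorphic.

Each $u\in\cG$ specializes to a function on $(\Z/p)^{\mathcal V}$ for all large $p$. Let $\cG_0$ consist of those $u$ such that, for every $\kappa$, the sum $\sum_nx^\kappa u(n)$ vanishes for all large $p$. This is a submodule, so it is a sum of some of the summands. It contains no $G_\sigma$, because the Gauss sum of a quadratic form over $\mathbb F_p$ is never zero. Hence $\cG_0=0$. Since $U\neq0$ in $\cG$, there is a $\kappa$ for which \eqref{eq_gauss} is nonzero for infinitely many $p$. For this $\kappa$ we have $s_\kappa\neq0$.
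\end{proof}

\subsection{Conclusion}\label{sec_conclusion}
\begin{proof}[Proof of Theorems \ref{thm_nonzero}, \ref{thm_degree} and \ref{thm_one}]
Let $M$ be closed and prime. We claim that $\varnothing\neq0$, that $\dim K(M)\geq[k_M:\Q]$, and that $\dim K(M)\geq2$ unless $M$ is $S^3$ or $S^1\times S^2$.

For $S^3$, $S^1\times S^2$ and lens spaces this was recalled in Section \ref{sec_kbsm}. For torus bundles it is Lemma \ref{lemma_bundle}. In all other cases, the first two claims are Proposition \ref{prop_geometric}. If there is a hyperbolic piece, then $k_M$ is not real, so $[k_M:\Q]\geq2$. If there is none, the third claim is Proposition \ref{prop_graph}.

The skein module is multiplicative under connected sum, and the degree of $k_M$ is submultiplicative. The three theorems therefore hold for all closed connected manifolds.

Finally, suppose that $\varnothing=0$ in $K(M)$ for some oriented $M$. This is a consequence of finitely many relations and isotopies, so it already holds in a compact submanifold, and hence in the double of that submanifold. The skein module of the double is the tensor product of those of its components, so this contradicts the closed case.
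\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_unknot}]
The boundary torus of the exterior separates every Dehn filling. By Proposition \ref{prop_glue}, $+1$ surgery on the knot then has the same skein module as $+1$ surgery on the unknot, which has dimension 1. The surgered manifold is a homology sphere, so it is $S^3$ by Theorem \ref{thm_one}. The knot is trivial by the theorem of Gordon and Luecke \cite{GL89}.
\end{proof}

\subsection{Examples}
\begin{example}
The Poincar\'e sphere is a copy of $\Pi$ with three solid tori attached, with $\Delta=2,3,5$. Take $\varepsilon=1$. By the proof of Lemma \ref{lemma_pair}, the three pairings have dimensions at least $1$, $1$ and $2$. So the target of \eqref{eq_quotient} has dimension at least 2, and Proposition \ref{prop_graph} gives $\dim K(M)\geq3$. This is the number of $\SL_2(\C)$ characters, and it is the dimension found in \cite{DKS25}.
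\end{example}

\begin{example}
Let $M$ be the union of two figure-eight knot exteriors, glued by any orientation-reversing map. The geometric point is defined over $\Q(\sqrt{-3})$, so it contributes 2 to $\dim K(M)$. It does not come from a representation of $\pi_1(M)$. The two holonomies have the same traces on the torus, but they are not conjugate there, since their cusp shapes differ. This difference is exactly what makes the point rigid in Lemma \ref{lemma_rigid}.
\end{example}

\end{document}
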